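# Decoupling over the space of lattices and the Weyl remainder of Heisenberg manifolds

Claude

*Autonomous unpublished manuscript*

## 1. Results

Fix $l\ge1$, and let $R(\lambda)$ be the remainder in Weyl's law for the $(2l+1)$-dimensional Heisenberg manifold $(H_l/\Gamma,g_l)$ studied by Zhai [Z]. We consider three statements:
$$R(\lambda)\ll\lambda^{l-1/2+\theta+\varepsilon},\tag{1.1}$$
$$\int_1^T|R(\lambda)|^A\,d\lambda\ll T^{1+A(l-1/4)+\varepsilon},\tag{1.2}$$
$$\int_1^TR(\lambda)^k\,d\lambda=C_kT^{1+k(l-1/4)}+O\big(T^{1+k(l-1/4)-\delta_k+\varepsilon}\big).\tag{1.3}$$
We also consider them for the circle remainder $R_\circ(x)=\#\{(p,q)\in\mathbb Z^2:p^2+q^2\le x\}-\pi x$, with $l=1/2$ in the exponents.

**Previous results.** Zhai [Z] obtained (1.1) with Huxley's exponent $\theta=131/416$ [H]. He proved (1.2) for $A\le262/27=9.70\ldots$ and (1.3) for $3\le k\le9$. I know of no later improvement of these results stated for $R$.

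For $R_\circ$, the exponent $\theta$ has since been lowered to $0.314483\ldots$ by Li and Yang [LY], to $209/670=0.311940\ldots$ by Cen, Gao, Zhang and Zhang [CGZZ], and to $293/940=0.311702\ldots$ by Wang [W].

Ivić's large-value method [I] converts these exponents into $A=8\theta/(4\theta-1)$. Wang's exponent gives $A=293/29=10.103\ldots$, which already suffices for a tenth moment. We therefore take $\theta=293/940$ and $A=293/29$ as the values to beat in both problems.

**Theorem.** *For both $R$ and $R_\circ$, the bounds (1.1) and (1.2) hold with*
$$\theta=\frac9{29}=0.310344\ldots,\qquad A=\frac{136}{13}=10.461\ldots.$$
*Formula (1.3) holds for $5\le k\le10$, with $C_k$ given in §7 and $\delta_k$ as follows.*

| $k$ | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|
| $\delta_k$ | $1/20$ | $1/62$ | $1/62$ | $1/127$ | $1/170$ | $1/434$ |
| [Z], approximately | $1/53$ | $1/135$ | $1/370$ | $1/1169$ | $1/5640$ | none |

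The proof quotes one very recent result, the level-set estimate (2.2) from [W], on which the exponent $293/940$ also rests. **Without (2.2)** we prove the theorem with
$$\theta=\frac{97}{312}=0.310897\ldots,\qquad A=\frac{196}{19}=10.315\ldots,\qquad\delta_{10}=\frac1{620},$$
and the same $\delta_5,\dots,\delta_9$. These values also beat the previous ones.

In both versions $A>8\theta/(4\theta-1)$, so the moment range goes beyond what Ivić's method gives even from our own pointwise bound. We do not reach $k=11$, and we do not improve $\delta_3$ or $\delta_4$.

**Method.** The framework is the Bombieri–Iwaniec method of [IM] and [H], applied directly to the Voronoi series. There are three new ingredients.

1. We prove a sharp twelfth-moment estimate for the short sums, averaged over the space of lattices (Proposition 1(b)), and a mixed-norm variant. Invariance of Haar measure supplies, at every scale, the cubic term needed to decouple along the twisted cubic. The localisation to thin slabs is the device of Pramanik and Seeger [PS].
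2. We apply the large sieve to many spectral parameters at once (Proposition 2).
3. For the shortest sums we use Vinogradov's method, as in [HB], [CGZZ] and [W], but with mean values of degree six. This makes the spacing problem elementary (Proposition 3).

Proposition 1(a) is a lattice version of the cone distribution estimate of [CGZZ], and is proved by the same idea.

**Notation.** We put $e(x)=e^{2\pi ix}$. The parameter $F$ is large, and $a\lesssim b$ means $a\ll_\varepsilon F^\varepsilon b$ for every $\varepsilon>0$. For $v=(v_1,v_2)$ with $v_2>0$, put
$$s(v)=v_1/v_2,\qquad\Phi(v)=v_1^2/v_2.$$
A *weight* is a smooth function supported in a fixed compact subset of $\{v_2>0\}$, with each derivative bounded. The symbol $L^p_\#$ denotes a norm for normalised measure.

## 2. Quoted estimates

**(A) Decoupling for the twisted cubic [BDG].** Let $\Gamma(s)=(s,s^2,s^3)$. Let $J$ run over boundedly overlapping intervals of length $O(1/B)$ in a bounded set, and let $T_J(x)=\sum_{s\in J}a_{J,s}e(x\cdot\Gamma(s))$ be finite sums. For every fixed $N$,
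$$\Big\|\sum_JT_J\Big\|_{L^{12}_\#(|x|\le B^4)}\ll B^\varepsilon\Big(\sum_J\|T_J\|^2_{L^{12}_\#(|x|\le2B^4)}\Big)^{1/2}+B^{-N}\sum|a_{J,s}|.$$
This follows from the usual form on multiplying by a bump function at scale $B^4$, whose Fourier transform is negligible outside the ball of radius $B^{-3}$.

**(B) The wave envelope estimate [GM, Theorem 2].** Let $f$ be a Schwartz function with Fourier support in the $P^{-1}$-neighbourhood of the cone $\{\zeta_1^2+\zeta_2^2=\zeta_3^2,\ \frac12\le|\zeta_3|\le1\}$. Let $f_\vartheta$ be its Fourier restrictions to the sectors $\vartheta$ of aperture $P^{-1/2}$.

For dyadic $\sigma\in[P^{-1/2},1]$ and each sector $\tau$ of aperture $\sigma$, tile $\mathbb R^3$ by boxes $U$ with sides $\sigma^2P$, $\sigma P$ and $P$. These sides lie along the generator, the angular direction and the normal of $\tau$, respectively. Put
$$m_U=|U|^{-1}\int\sum_{\vartheta\subset\tau}|f_\vartheta|^2W_U,$$
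where $W_U$ has size $1$ on $U$ and decays like a large power away from it. Then
$$\alpha^4\,|\{|f|>\alpha\}|\ll P^\varepsilon\sum_{\sigma,\tau}\ \sum_{U:\ m_U\ge c_\varepsilon P^{-\varepsilon}\alpha^2\sigma^2}|U|\,m_U^2 .$$

**(C) Weyl sums.** Let $\mathcal W(\alpha)=\sum_{n\le J}b_ne(\alpha_1n+\dots+\alpha_6n^6)$ with $|b_n|\le1$. Let $\mathcal I$ be an interval with $J^{-5}\le|\mathcal I|\le1$, and let $\mathfrak m(\lambda)$ be the measure of $\{\alpha\in\mathbb T^5\times\mathcal I:|\mathcal W(\alpha)|>\lambda\}$. Vinogradov's mean value theorem [BDG] gives
$$\mathfrak m(\lambda)\ll J^{\varepsilon-21}(J/\lambda)^{42}.\tag{2.1}$$
Wang [W, Proposition 2.1], using the small cap decoupling of Jeong and Oh, proves
$$\mathfrak m(\lambda)\ll J^{\varepsilon-21}\big(|\mathcal I|(J/\lambda)^{42}+(J/\lambda)^{30}\big).\tag{2.2}$$
We put $\mu=30$ when (2.2) is used, and $\mu=42$ when only (2.1) is used.

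## 3. Mean values over the space of lattices

For $L\ge1$, let $\mathcal L_L$ be the space of lattices in $\mathbb R^2$ of covolume $L^{-2}$, with its $SL_2(\mathbb R)$-invariant probability measure. A matrix of determinant $B>0$ maps $\mathcal L_L$ to $\mathcal L_{L/\sqrt B}$ and preserves measure. The dual torus $\mathbb T_\Lambda=\mathbb R^2/\Lambda^*$ also carries its probability measure. We write $\gcd v=m$ if $v$ is $m$ times a primitive vector of $\Lambda$.

We use three elementary facts.

**(F1)** By Poisson summation, $\|\sum_{v\in\Lambda}V(v)e(\xi\cdot v)\|_{L^1(\mathbb T_\Lambda)}\le\|\widehat V\|_1$ for $V\in C_c^\infty$. Hence multiplying the coefficients of a trigonometric polynomial by $V(v)$ increases its $L^p$ norms by a factor at most $\|\widehat V\|_1$. This quantity is unchanged by affine changes of variable and by linear phases.

**(F2)** The slopes $s(v)$ of primitive vectors in the support of a weight are $\gg L^{-2}$ apart, because their determinants are nonzero multiples of $L^{-2}$.

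**(F3)** Call $\Lambda$ *degenerate* if it has a nonzero vector shorter than $cL^{-2}$, where $c$ is a small constant. Its points in a given bounded set then lie on one line through $0$. If $\Lambda$ is not degenerate, a bounded set contains $O(L^2)$ of its points, and
$$\sum_{d\in\Lambda,\ 0<|d|\ll1}|d|^{-1}\ll L^2\log(2L).$$
To see this, treat the multiples of the shortest vector separately. There are $O(r^2L^2)$ other points with $|d|\le r$.

For a weight $W$, put
$$S_\Lambda(\xi)=\sum_{v\in\Lambda,\ \gcd v\le L}W(v)\,e(\xi\cdot v+P\Phi(v)),\qquad\|S\|_{r,p}=\big\|\,\|S_\Lambda\|_{L^p(\mathbb T_\Lambda)}\big\|_{L^r(\mathcal L_L)}.$$

**Proposition 1.** *Let $1\le L,P\le F$.*

*(a) We can write $S=S'+S''$ with $\|S'\|_{6,6}\lesssim L$ and $\|S''\|_{4,4}\lesssim L^{3/2}P^{-1/4}$.*

*(b) If $P\ge L^4$, then $\|S\|_{12,12}\lesssim L$.*

*(c) We have $\|S\|_{2,12}\lesssim L+L^{3/2}P^{-1/8}+L^{11/6}P^{-1/4}$.*

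**Proof.** The vectors with $\gcd v=m$ are the primitive vectors of $m\Lambda\in\mathcal L_{L/m}$. Summing the stated bounds over $m\le L$ costs only a logarithm. We may therefore restrict $S$ to primitive vectors, and we denote such sums by $\sum^*$.

**Step 1: a distribution estimate.** Fix $\Lambda$, coefficients $|a_v|\le1$ supported in the support of a weight, and an interval $\mathcal J$ of length $P$. We claim that, on $\mathbb T_\Lambda\times\mathcal J$,
$$\operatorname{Prob}\Big(\Big|\sum\nolimits^*a_ve(\xi\cdot v+\lambda\Phi(v))\Big|>\alpha\Big)\lesssim L^6\alpha^{-6}+L^6P^{-1}\alpha^{-4}.\tag{3.1}$$

We may assume that $\Lambda$ is not degenerate, that $\alpha\ll L^2$, and that $\mathcal J=[0,P]$. We may also assume $P\le L^4$: otherwise cut $\mathcal J$ into intervals of length $\asymp L^4$, for which the first term of (3.1) dominates. For bounded $P$, Parseval and the trivial bound suffice.

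The points $\zeta_v=(v,\Phi(v))$ lie on the cone $\zeta_2\zeta_3=\zeta_1^2$, which is linearly equivalent to the cone in (B). Choose a Schwartz function $\psi$ with $|\psi|\ge1$ on $[0,1]^3$ and with $\widehat\psi$ supported in a small ball. For each $\xi$, apply (B) to
$$f(x)=\psi(x/P)\sum\nolimits^*a_ve(\xi\cdot v+x\cdot\zeta_v).$$
After splitting into $O(1)$ sums, and dilating and rotating the cone for each, we may assume that every term has Fourier support in a single $\vartheta$.

By (F2), a sector $\tau$ contains $O(L^2\sigma)$ of the points, since $\sigma\ge P^{-1/2}\ge L^{-2}$. Write
$$\sum_{\vartheta\subset\tau}|f_\vartheta|^2=|\psi(x/P)|^2\,(A_\tau+h_\tau(x)),$$
where $A_\tau\ll L^2\sigma$ is the diagonal part. Split $m_U=m_U'+m_U''$ accordingly.

We may replace $W_U$ by a comparable weight with Fourier support in the box $U^*$ dual to $U$. Then $m_U''$ involves only the part $h_\tau^\flat$ of $h_\tau$ whose frequencies $\zeta_v-\zeta_{v'}$ lie in a bounded dilate of $U^*$.

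Suppose that $U$ occurs in (B) and $|m_U''|\le m_U'$. Since $m_U'\ll L^2\sigma$, we must have $\sigma\lesssim L^2/\alpha^2$. Such boxes contribute
$$\ll\sum_{\sigma\lesssim L^2/\alpha^2}\sigma^{-1}(L^2\sigma)^2P^3\lesssim P^3L^6\alpha^{-2}.$$
By Cauchy–Schwarz, the other boxes contribute $\ll\sum_{\sigma,\tau}\int|\psi(x/P)|^4|h_\tau^\flat|^2$.

We average this over $\xi$. Put $\Delta=(P\sigma^2)^{-1}\le1$. A difference $d=v-v'\ne0$ occurring in $h_\tau^\flat$ satisfies $|d|\ll\Delta$, and lies within $O(\sigma\Delta)$ of the line in the direction of $\tau$. So each $d$ occurs for $O(\Delta/|d|)$ sectors $\tau$, and arises from $O(L^2\sigma)$ pairs in each. Parseval and (F3) give
$$\sum_\tau\int_{\mathbb T_\Lambda}|h_\tau^\flat|^2d\xi\lesssim(L^2\sigma)^2\Delta L^2=L^6/P.$$
Finally, the average over $\xi$ of $|\{|f|>\alpha\}|$ is at least $P^3$ times the probability in (3.1). This proves (3.1).

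**Step 2: proof of (a).** Replace $\Lambda$ by $\operatorname{diag}(\rho,\rho^{-1})\Lambda$, with $\rho^3$ uniform in $[1,2]$. This preserves the measure on $\mathcal L_L$. It changes $P\Phi$ into $\rho^3P\Phi$, and $W(v)$ into $W(\rho v_1,v_2/\rho)$. Expand the latter in a rapidly convergent Fourier series in $\rho$. A union bound then shows that $S$ satisfies (3.1) as a function of $(\Lambda,\xi)$.

Take $S'=S\,1_{|S|\le\sqrt P}$ and $S''=S-S'$. Integrating (3.1) proves (a).

For nondegenerate $\Lambda$, (F1) and (F3) give a reproducing kernel for $S_\Lambda$ with $L^1$ norm $O(1)$ and $L^\infty$ norm $O(L^2)$. By Young's inequality,
$$\|S_\Lambda\|_{12}\ll L^{1/6}\|S'_\Lambda\|_6+L^{1/3}\|S''_\Lambda\|_4.$$
For degenerate $\Lambda$ we have $S_\Lambda\ll1$. Hence
$$\|S\|_{2,12}\lesssim L^{7/6}+L^{11/6}P^{-1/4}.\tag{3.2}$$

**Step 3: inserting a cubic phase.** Let $r\in\{2,12\}$, and put
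$$B=F^\varepsilon,\qquad L_n=LB^{-n/2},\qquad P_n=PB^{-2n}.$$
Only $n\ll1/\varepsilon$ will occur, so constants may depend on $n$.

Fix $y_0\asymp1$. We call $(s,y)=(s(v),B^4(v_2-y_0))$ the *slab coordinates*. Let $c_n=C+3n$ with $C$ a large constant. Let $W_n$ be a fixed smooth function of $(s,y)$, equal to $1$ on $[-c_n-1,c_n+1]^2$ and supported in $[-c_n-2,c_n+2]^2$.

For $\Lambda\in\mathcal L_{L_n}$ and $x\in\mathbb R^3$, put
$$T_n^V(\Lambda;\xi,x)=\sum\nolimits^*_{v\in\Lambda}V(v)\,e\big(\xi\cdot v+P_n\Phi(v)+x\cdot\Gamma(s(v))\big).$$
Let $N_n$ be the $L^r(\mathcal L_{L_n})$ norm of $\|T_n^{W_n}\|_{L^{12}_\#(\xi\in\mathbb T_\Lambda,\ |x|\le B^4)}$.

*Claim.* Suppose $P_n\ge B^9$. Let $V$ have bounded derivatives in slab coordinates and support in $[-c_n,c_n]^2$. Then, for every probability measure $\nu$ on $\{|x|\le B^4/2\}$,
$$\big\|\,\|T_n^V\|_{L^{12}(d\xi\,d\nu)}\big\|_{L^r(\mathcal L_{L_n})}\ll N_n.\tag{3.3}$$

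For $z\in\mathbb R^3$ with $|z|\le B^4/2$, define $g_z\in SL_2(\mathbb R)$ by
$$g_zv=\Big(\rho v_1,\ \rho^{-1}\Big(v_2-\frac{z_3v_1}{y_0P_n}\Big)\Big),\qquad\rho^3=1+\frac{z_2}{y_0P_n}.$$
On the support of $W_n$ we have
$$\begin{aligned}P_n\Phi(g_zv)&=P_n\Phi(v)+\frac{v_2}{y_0}(z_2s^2+z_3s^3)+O(B^8/P_n)\\&=P_n\Phi(v)+z\cdot\Gamma(s)-\frac{z_1v_1}{y_0}+O(1).\end{aligned}$$
Also $x\cdot\Gamma(s(g_zv))=x\cdot\Gamma(s)+O(B^8/P_n)$. All these error terms have bounded derivatives in slab coordinates. So does $V(g_zv)$, and it is supported where $W_n=1$. By (F1),
$$\|T_n^V(g_z\Lambda;\cdot,x)\|_{12}\ll\|T_n^{W_n}(\Lambda;\cdot,x+z)\|_{12}.$$

Take the $L^{12}(d\nu(x))$ norm, and then the $L^r_\#$ norm in $(z,\Lambda)$. By invariance of the measure, the left side becomes the left side of (3.3). On the right, the $L^r_\#$ norm in $z$ is at most the $L^{12}_\#$ norm. The variable $x+z$ has density $O(B^{-12})$ and lies in the ball of radius $B^4$. This proves the claim.

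**Step 4: iteration.** Using a smooth partition of unity in $s$, cut $T_n^{W_n}$ into $O(B)$ pieces with $|s-s_0|\le1/B$. Apply (A) for each $(\Lambda,\xi)$, and then Minkowski's inequality in $\xi$ and in $\Lambda$. The last step is valid because $r\ge2$.

In the piece centred at $s_0$, substitute $v'=(B(v_1-s_0v_2),v_2)$. This maps $\mathcal L_{L_n}$ to $\mathcal L_{L_{n+1}}$ and preserves measure. Moreover,
$$P_n\Phi(v)=P_{n+1}\Phi(v')+\text{linear},\qquad x\cdot\Gamma(s(v))=x'\cdot\Gamma(s(v'))+\text{const},$$
where $x'$ depends only on $x$ and $s_0$, and $|x'|\ll B^3$. Thus (3.3) applies to each piece at level $n+1$, and
$$N_n\ll B^{1/2+\varepsilon}N_{n+1}+1\qquad(P_{n+1}\ge B^9).$$

The weight $W$ is a sum of $O(B^4)$ slab weights, with various $y_0$. We begin the iteration by applying (3.3) to each, with $\nu$ the point mass at $0$. We end it by using (F1) to remove $W_ne(x\cdot\Gamma)$ at a cost $B^{O(1)}$. This gives
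$$\|S\|_{r,12}\ll F^{O(\varepsilon)}B^{n/2}\big(1+\|S^{(n)}\|_{r,12}\big),\tag{3.4}$$
where $S^{(n)}$ is a primitive sum with parameters $L_n,P_n$ and a fixed weight. Inequality (3.4) holds if $P_n\ge B^9$, and trivially if $n=0$.

Given $1\le K\le\min(L^2,P^{1/2})$, we can choose such an $n$ with $KB^{-6}\le B^n\le K$. If $P\ge L^4$, take $K=L^2$ and use $S^{(n)}\ll L_n^2\le B^6$. This proves (b), and also (c) in this range.

In general, (3.2) and (3.4) give
$$\|S\|_{2,12}\lesssim L^{7/6}K^{-1/12}+L^{11/6}P^{-1/4}K^{1/12}.$$
For $P\le L^4$, take $K=\max(1,P^{3/2}L^{-4})$. This proves (c). ∎

## 4. The large sieve

Let $1\le Y\ll H\le F$, and put
$$H_1=HY,\qquad H_2=H/Y,\qquad\mathcal G=H_1^{-1}\mathbb Z\times H_2^{-1}\mathbb Z.$$
Let $w$ be a weight and let $\varphi(u)=u_2f(s(u))$. Here $f$ is a fixed smooth function with $f''\ne0$ on an open interval containing $s(\operatorname{supp}w)$. For any interval $I$ and any $\xi_0\in\mathbb R^2$, put
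$$Z(t)=\sum_{u\in\mathcal G,\ s(u)\in I}w(u)\,e(tF\varphi(u)+\xi_0\cdot u),\qquad1\le t\le2.$$

**Proposition 2.** *Let $1\le M\le F^{1/3}$ be an integer, and put*
$$Q=(F^2/M)^{1/10},\qquad L=H/Q,\qquad P=F/Q^4.$$
*Assume $1\le L\le Q^2$.*

*(a) For $M=1$ we have $Z(t)\lesssim YH^2\big(L^{-5/6}+L^{-1/3}P^{-1/8}+P^{-1/4}\big)$.*

*(b) Suppose that $t_1,\dots,t_M\in[1,2]$ satisfy, for all complex $c_i$,*
$$\sum_{u\in\mathcal G\cap\operatorname{supp}w}\Big|\sum_ic_ie(t_iF\varphi(u))\Big|^2\lesssim H^2\sum_i|c_i|^2.\tag{4.1}$$
*Then*
$$\frac1M\sum_i|Z(t_i)|\lesssim YH^2\big(L^{-2/3}+P^{-1/4}\big).$$
*If $F\ge H^4$, the right side may be replaced by $YH^2L^{-5/6}$.*

**Proof.** We may assume $f''>0$. Note that $P^2=MQ^2$ and $1\le P\le Q^2$. Write $\sum|Z(t_i)|=\sum c_iZ(t_i)$ with $|c_i|=1$.

**Dissection.** Cut $[1,2]$ into intervals $[t_k^*,t_k^*+1/P)$. Suppose the $k$-th contains $M_k$ of the $t_i$, and let $\mathcal F_k(u)=\sum c_ie(t_iF\varphi(u))$ be the sum over these.

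Put $x_j=j/Q^2$ and $D_ju=(Q^2(u_1-x_ju_2),u_2)$, so that $D_j\mathcal G\in\mathcal L_L$. Insert a smooth partition of unity $\sum_j\chi_j(u)=1$, where $\chi_j(u)=\chi(s(D_ju))$ and $\chi$ has compact support. We call the $O(Q^2)$ relevant indices $j$ *arcs*.

We discard three sets of terms:

- The points with $\gcd u>L$. There are $\ll\sum_{m>L}H^2/m^2\ll H^2/L$ of them.
- The arcs for which $D_j\mathcal G$ is degenerate. Each has at most $L$ remaining points.
- The $O(1)$ arcs meeting an endpoint of $I$. Each has $O(L^2)$ remaining points.

Since $L\le Q^2$, the total error is $O(MH^2/L)$, which is acceptable.

**Reduction to the model sum.** Put $\rho_{jk}=(t_k^*f''(x_j)/2)^{1/3}$ and $D_{jk}=\operatorname{diag}(\rho_{jk},\rho_{jk}^{-1})D_j$. For a small constant $\delta$, let
$$\mathcal N=\{g\in SL_2(\mathbb R):|g_{12}|\le1,\ |g_{21}|\le\delta/P,\ |g_{22}-1|\le\delta/P\}.$$
Its Haar measure is $|\mathcal N|\asymp P^{-2}$. We have the identity
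$$\Phi(gv)=\frac{v_1^2}{g_{22}^2(g_{21}v_1+g_{22}v_2)}+\text{a linear form in }v.$$
Combine it with Taylor's formula and $F/Q^6\le1$. For $g\in\mathcal N$, for $u$ on the $j$-th arc and for $t_i$ in the $k$-th interval, we obtain
$$t_iF\varphi(u)=P\Phi(v)+\text{linear}+O(1),\qquad v=gD_{jk}u,\tag{4.2}$$
where the error has bounded derivatives in $v$.

On the torus of $\Lambda=gD_{jk}\mathcal G$, define
$$G_{jkg}(\xi)=\sum_{u\in\mathcal G}w(u)\chi_j(u)e(\xi_0\cdot u)\,\mathcal F_k(u)\,e(-P\Phi(v)-\xi\cdot v).$$
By (4.2), (F1) and (F3),
$$\|G_{jkg}\|_1\ll M_k,\qquad\|G_{jkg}\|_\infty\ll M_kL^2.\tag{4.3}$$

Choose a weight $W$ equal to $1$ at all the points $v$ that occur. By Parseval, the contribution of $(j,k)$ to our sum equals $\int S_\Lambda G_{jkg}\,d\xi$ for every $g\in\mathcal N$. Average over $g$ and fold the integral onto $\mathcal L_L$. With Haar measure suitably normalised, the whole sum becomes
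$$\int_{\mathcal L_L}\int_{\mathbb T_\Lambda}S_\Lambda G_\Lambda,\qquad G_\Lambda=\frac1{|\mathcal N|}\sum_{j,k}\ \sum_{g\in\mathcal N:\ gD_{jk}\mathcal G=\Lambda}G_{jkg}.\tag{4.4}$$
By (4.3), $\|G\|_{1,1}\ll MQ^2$.

**Coincidences.** Call $(j,k,j',k',\gamma)$ a *coincidence* if $\gamma\in SL_2(\mathbb R)$ preserves $\mathcal G$ and $D_{j'k'}\gamma D_{jk}^{-1}\in\mathcal N^{-1}\mathcal N$. Suppose that $\|G_{jkg}\|_p\le n_{jk}$ for all $g$. Expanding the square and unfolding gives
$$\|G\|_{2,p}^2\ll P^2\sum_{\text{coincidences}}n_{jk}n_{j'k'}.$$

Write $\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}$, so that $a,d\in\mathbb Z$, $b\in Y^{-2}\mathbb Z$ and $c\in Y^2\mathbb Z$. Put $x=x_j$ and $x'=x_{j'}$. Then
$$D_{j'}\gamma D_j^{-1}=\begin{pmatrix}a-cx'&Q^2(ax+b-x'(cx+d))\\c/Q^2&cx+d\end{pmatrix}.$$
A coincidence therefore satisfies
$$c\ll\frac{Q^2}P,\quad a-cx'\ll1,\quad cx+d=\frac{\rho_{j'k'}}{\rho_{jk}}+O\Big(\frac1P\Big),\quad x'=\frac{ax+b}{cx+d}+O\Big(\frac1{Q^2}\Big).\tag{4.5}$$

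Let $C_0$ be a large constant. There are $O(Y^2)$ possible matrices with $|c|\le C_0$. Given such a matrix and $(j,k)$, the last two conditions leave $O(1)$ choices of $j'$, and then $O(1)$ choices of $k'$. The same holds with the two pairs exchanged. So these coincidences contribute $\ll Y^2\sum n_{jk}^2$.

Now let $|c|>C_0$, and fix $k,k',\gamma$. Suppose $(x,x')$ and $(\tilde x,\tilde x')$ both satisfy (4.5). The last condition gives $|x'-\tilde x'|\ll|x-\tilde x|+Q^{-2}$. The third then gives
$$|c|\,|x-\tilde x|\ll|x-\tilde x|+1/P.$$
As $C_0$ is large, $x$ lies in an interval of length $O(1/(|c|P))$. This leaves $O(Q^2/(|c|P))$ pairs $(j,j')$.

For each $c$ there are $O(|c|Y^2)$ matrices, since $a,d\ll|c|$ and $ad\equiv1\pmod{c/Y^2}$. There are $O(Q^2/(PY^2))$ nonzero values of $c$. Each pair $(k,k')$ thus has $O(Q^4/P^2)$ such coincidences. Altogether,
$$\|G\|_{2,p}^2\ll Y^2P^2\sum_{j,k}n_{jk}^2+Q^4\Big(\sum_k\max_jn_{jk}\Big)^2.\tag{4.6}$$

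**Conclusion.** For (a), take $p=12/11$. By (4.3) we may take $n_{jk}\ll L^{1/6}$, so $\|G\|_{2,12/11}\ll YQ^2L^{1/6}$. Apply Hölder's inequality and Proposition 1(c) to (4.4), and use $Q^2L^2=H^2$.

For (b), take $n_{jk}=\|G_{jkg}\|_2$, which is independent of $g$. We have $n_{jk}\ll M_kL$ by (4.3), and $\sum n_{jk}^2\lesssim MH^2$ by (4.1). Hence $\|G\|_{2,2}\lesssim YLMQ^2$. Interpolating with the $L^1$ bound gives, for $p\ge2$ and its conjugate $p'$,
$$\|G\|_{p',p'}\lesssim MQ^2(YL)^{2/p}.$$
Use Proposition 1(a) with $p=6$ and $p=4$. If $F\ge H^4$, then $P\ge L^4$, and we use Proposition 1(b) with $p=12$. ∎

## 5. The shortest sums

**Proposition 3.** *Suppose that $H^4\le F\le H^{16/3}$, and that $\Psi=\partial_1^5\varphi$ has nonzero Hessian determinant on $\operatorname{supp}w$. Then*
$$Z(t)\lesssim YH^2\beta^{1/\mu},\qquad\beta=(1+FH^{-5})(H^{-2}+F^{-3/7}).$$

**Proof.** Put $\eta=F^{-1/7}$. If $H_2\eta<1$, then $Y>H^{5/21}$ and the claim is trivial. So assume $H_2\eta\ge1$.

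By Euler's relation, the Jacobian of $(\Psi,\partial_1\Psi)$ is $\frac15u_2\det\operatorname{Hess}\Psi$. After a partition of unity, we may therefore work in a small disc on which this map is bi-Lipschitz and $\operatorname{Hess}\Psi$ is nearly constant.

Let $J=\lfloor H_1\eta\rfloor$. Average $Z$ over the shifts $u\mapsto u+(n/H_1,0)$ with $1\le n\le J$. The endpoints of $I$ cause an error $O(JH_2)=O(H^2\eta)$.

Let $A_1(u),\dots,A_6(u)$ be the Taylor coefficients of the phase in $n$. The Taylor remainder has derivative $O(1/J)$. Let $G_u$ be the $L^1$-normalised indicator of the box $|\alpha_i-A_i(u)|\le J^{-i}$ in $\mathbb T^5\times\mathbb R$, and put $G=\sum_uG_u$. Partial summation, averaged over each box, gives
$$Z\ll H^2\eta+\frac1J\max_{J'\le J}\int\Big|\sum_{n\le J'}e(\alpha_1n+\dots+\alpha_6n^6)\Big|\,G(\alpha)\,d\alpha.\tag{5.1}$$

Clearly $\|G\|_1\ll H^2$. To bound $\|G\|_2$, first regard $\alpha_5$ as a real variable. If the boxes of $u$ and $u+d$ meet, then
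$$\Psi(u+d)-\Psi(u)\ll\eta^2,\qquad\partial_1\Psi(u+d)-\partial_1\Psi(u)\ll\eta.$$
Hence $|d|\ll\eta$ and $\nabla\Psi(u)\cdot d\ll\eta^2$.

For fixed $d\ne0$, one partial derivative of $u\mapsto\nabla\Psi(u)\cdot d$ has size $\gg|d|$ throughout the disc. Since $\eta^2/|d|\gg\eta\ge1/H_2$, there are $O(H^2\eta^2/|d|)$ possible $u$. Also
$$\sum_{d\in\mathcal G,\ 0<|d|\ll\eta}|d|^{-1}\ll H^2\eta+H_1\log F\lesssim H^2\eta.$$
So $\lesssim H^2+H^4\eta^3$ pairs of boxes meet. Reducing $\alpha_5$ modulo $1$ multiplies the squared norm by $O(1+FH^{-5})$. Thus $\|G\|_2^2\lesssim J^{21}H^4\beta$.

On the support of $G$, the variable $\alpha_6$ lies in an interval $\mathcal I$ of length $\asymp FH^{-6}$. Our assumptions give $J^{-5}\le|\mathcal I|\le1$. By Cauchy–Schwarz on each level set, the integral in (5.1) is
$$\lesssim H^2\int_0^J\min\Big(1,\big(\beta J^{21}\mathfrak m(\lambda)\big)^{1/2}\Big)\,d\lambda.$$
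By (2.1) this is $\lesssim H^2J\beta^{1/42}$. By (2.2) it is $\lesssim H^2J\big((|\mathcal I|\beta)^{1/42}+\beta^{1/30}\big)$. Finally, $F\le H^{16/3}$ implies $|\mathcal I|\ll\beta^{2/5}$, so the term $\beta^{1/30}$ dominates. ∎

## 6. Proof of (1.1) and (1.2)

### A truncated Voronoi formula

In the Heisenberg case, define $E$ by
$$R(2\pi t^2)=\kappa\,t^{2l-1/2}E(t),\qquad\kappa=\frac{2^{2-l}}{(l-1)!\,\pi}.$$
Put $\phi_0=-\pi/4$, $\omega(x)=x(1-x^2)^{l-1}$ and
$$a(n)={\sum_{\substack{pq=n,\ 1\le q\le p\\p\equiv q\ (2)}}}'(-1)^{lq}\,\omega\big(\sqrt{q/p}\big).$$
The prime gives weight $\frac12$ to the terms with $p=q$. These terms vanish for $l>1$. For $l=1$ they must be kept, although they are absent from [Z, (6.9)].

In the circle case, put $R_\circ(t^2)=-\pi^{-1}t^{1/2}E(t)$ and $\phi_0=\pi/4$, and let $a(n)$ be the number of representations of $n$ as a sum of two squares.

Fix an even smooth $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
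$$E_{\le H}(t)=\sum_na(n)n^{-3/4}\chi(\sqrt n/H)\cos(2\pi t\sqrt n+\phi_0).$$

**Lemma 4.** *For $X\le t\le2X$ and $1\le H\le X^{2/3}$,*
$$E(t)=E_{\le H}(t)+O(X^{1/2+\varepsilon}/H).$$

**Proof.** For the circle, average the classical truncated Voronoi formula over its truncation point.

In the Heisenberg case, [Z, Lemma 3.1] states that, with $\psi(x)=\{x\}-\frac12$,
$$E(t)=-\pi t^{-1/2}\sum_{m\le t}\omega(m/t)\,\psi\Big(\frac{t^2}{2m}-\frac m2-\frac l2\Big)+O(t^{-1/2}).$$
We proceed as in [Z, §6], for $X/2\le t\le3X$. Choose $i_0$ with $2^{i_0}\asymp X^{3/4}$, and discard the terms $m\le2^{-i_0}t$. With $J=X^{10}$, insert
$$\psi(x)=-\sum_{q\le J}\frac{\sin2\pi qx}{\pi q}+O\Big(\min\Big(1,\frac1{J\|x\|}\Big)\Big).$$
The error term contributes a function $E^*$ with $\int_{X/2}^{3X}|E^*|\ll X^{-8}$.

Apply van der Corput's transformation [Z, Lemma 4.3] to the phase $q(t^2/2m-m/2)$ on each range $2^{-i-1}t<m\le2^{-i}t$. At the endpoints the derivative lies in $\frac12\mathbb Z$. The error is therefore $O(\log X)$, provided that stationary points at endpoints have weight $\frac12$.

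The stationary points are $m=t\sqrt{q/p}$ with $p\equiv q\pmod2$. Each contributes $\omega(\sqrt{q/p})\,t^{1/2}q^{1/4}p^{-3/4}e(t\sqrt{pq}+\frac18)$. Hence
$$E(t)=\sum_{n\le X^{O(1)}}\tilde a(n)n^{-3/4}\cos(2\pi t\sqrt n-\pi/4)+E^*(t)+O(X^{-1/2+\varepsilon}).\tag{6.1}$$
Here $\tilde a(n)\ll n^\varepsilon$ is independent of $t$, and equals $a(n)$ for $n<4^{i_0}$.

By [Z, §3.2], the spectrum has two parts. One is the spectrum of a torus, whose counting function is $c\lambda^l+O(\lambda^{l-1/2})$. The other consists of numbers $2\pi d$, $d\in\mathbb N$, with multiplicity $O(d^{l-1/2+\varepsilon})$. Therefore
$$E(t+u)-E(t)\ll X^{1/2+\varepsilon}(|u|+X^{-1})\qquad(X\le t\le2X,\ |u|\le X/2).$$
It follows that
$$E(t)=\int_{|u|\le X/2}E(t+u)\,H\widehat\chi(Hu)\,du+O(X^{1/2+\varepsilon}/H).$$
Inserting (6.1) proves the lemma. ∎

### Dyadic blocks

For dyadic $2\le H\le X^{2/3}$, put $E_H=E_{\le H}-E_{\le H/2}$. Write $H=X^h$ and $F=XH$. The trivial bound and Lemma 4 give
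$$E_H\lesssim X^{\min(h/2,\ 1/2-h)}.\tag{6.2}$$

In the Heisenberg case, split $p/q$ into ranges $[Y^2,4Y^2)$ with $Y$ dyadic. Put $u=(p/(HY),qY/H)$ and $f(s)=\sqrt s$. The parity condition and the sign are expressed by linear phases. The factor $\omega(\sqrt{q/p})$ is $Y^{-1}$ times a uniformly smooth function of $s(u)\in[1,4)$. The terms with $p=q$ contribute $O(1)$. Thus
$$|E_H(t)|\ll1+H^{-3/2}\sum Y^{-1}|Z(t/X)|,\tag{6.3}$$
with $O(\log X)$ sums $Z$ of the type in §4. The factor $Y^{-1}$ cancels the factor $Y$ in Propositions 2 and 3.

In the circle case, (6.3) holds by symmetry, with $Y=1$, $f(s)=\sqrt{1+s^2}$ and $I=[-1,1)$.

The Hessian determinant in Proposition 3 equals $-5u_2^{-12}\big(5(f^{(6)})^2-4f^{(5)}f^{(7)}\big)$. For $f=\sqrt s$ this is a nonzero monomial. For $f=\sqrt{1+s^2}$ the expression in brackets is
$$675\,(15+60s^2+160s^4+32s^6+64s^8)(1+s^2)^{-11}>0.$$
So in both cases Proposition 3 gives, for $3/13\le h\le1/3$,
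$$E_H\lesssim X^{g(h)},\qquad g(h)=\frac h2-\frac1\mu\min\Big(6h-1,\ 2h,\ \frac{3(1+h)}7\Big).\tag{6.4}$$
The function $g$ is increasing. For $h\le3/13$, (6.2) gives the exponent $3/26$.

We use the following parameters.

| $\mu$ | $h_0$ | $z_0$ | $h_1$ | $z_1$ |
|---|---|---|---|---|
| 30 | $3/11$ | $13/110$ | $8/29$ | $7/58$ |
| 42 | $21/79$ | $19/158$ | $7/26$ | $19/156$ |

In both rows,
$$\tfrac3{26}<z_0=g(h_0),\qquad3h_0=2-10z_0,\qquad g(h_1)\le z_1=\tfrac{1-h_1}6,\qquad z_1\ge\tfrac7{58}.$$
The exponents in §1 are $\theta=\frac14+\frac12z_1$ and $A=2+1/z_0$.

### The pointwise bound

We show that $E_H\lesssim X^{z_1}$ for every $H$. For $h\le h_1$ this follows from (6.2) and (6.4). For $h\ge11/29$ it follows from (6.2).

For $h_1\le h\le11/29$, apply Proposition 2(a), with $P=Q=F^{1/5}$. It gives the exponent
$$\max\Big(\frac{1-h}6,\ \frac{1+5h}{24},\ \frac{9h-1}{20}\Big).$$
The first entry is at most $z_1$. The other two are increasing, and equal $7/58$ at $h=11/29$. Lemma 4 now gives $E(t)\lesssim X^{z_1}$, which is (1.1).

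### The moment bound

From now on, norms are taken over $[X,2X]$ with normalised measure. We prove
$$\|E_H\|_A\lesssim1.\tag{6.5}$$
Together with Lemma 4, this gives (1.2).

Let $z\ge0$, and take a maximal $H^{-1}$-separated set $t_1,\dots,t_M$ in $\{|E_H|\ge X^z\}$. This level set has normalised measure $O(M/F)$. It therefore suffices to show
$$M\lesssim X^{1+h-Az}.\tag{6.6}$$

We begin with Ivić's argument [I]. The first derivative test and the classical exponent pair $(\frac29,\frac{11}{18})$ give
$$\sum_{n\asymp H^2}e(u\sqrt n)\ll H/|u|+H|u|^{2/9}.$$
If $M'$ of the points lie in an interval of length $X_0$, then expanding the square shows that, for these points,
$$\sum_{n\asymp H^2}\Big|\sum_ic_ie(t_i\sqrt n)\Big|^2\lesssim\big(H^2+M'HX_0^{2/9}\big)\sum_i|c_i|^2.\tag{6.7}$$
By duality, $M'X^{2z}\lesssim H+M'X_0^{2/9}$. Taking $X_0=X^{9z-\varepsilon}$ gives
$$M\lesssim X^{h-2z}+X^{1+h-11z}.\tag{6.8}$$
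Since $A<11$ and $(A-2)z_0=1$, this proves (6.6) for $z\le z_0+\varepsilon$, up to a factor $X^{O(\varepsilon)}$.

Now let $z>z_0+\varepsilon$ and $M=X^m\ge1$. By (6.2) and (6.4), for large $X$,
$$h_0<h<\tfrac12-z_0<0.39,\qquad z<\tfrac15.$$
Since $z_0>1/9$, (6.8) gives $M\le HX^{-2/9}\le F^{1/3}$. Thus (6.7) with $X_0=X$, together with the divisor bound, proves (4.1) for the points $t_i/X$.

In Proposition 2(b) we have
$$L=X^{(8h-2+m)/10},\qquad P=X^{(1+h+2m)/5},\qquad1\le L\le Q^2.$$
We apply it to (6.3), and suppress terms $O(\varepsilon)$ in the exponents.

If $h\le1/3$, then $F\ge H^4$, and we obtain $m\le2-2h-12z$. This implies (6.6), because
$$(12-A)z\ge10z_0-1=1-3h_0\ge1-3h.$$

If $h>1/3$, we obtain
$$m\le2-\frac h2-15z\qquad\text{or}\qquad m\le\frac{9h-1}2-10z.$$
The first alternative implies (6.6) because $(15-A)z\ge13z_0-1>\frac12>1-\frac{3h}2$. The second implies (6.6) because $(A-10)z<\frac1{10}<\frac{3-7h}2$.

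This proves (6.5), and hence (1.2). ∎

## 7. The asymptotic formulas

Put
$$\mathfrak M_k=2^{-k}\sum_{\sigma\in\{\pm1\}^k}\cos\Big(\frac\pi4\sum_i\sigma_i\Big)\sum_{\sum\sigma_i\sqrt{n_i}=0}\ \prod_{i=1}^k\frac{a(n_i)}{n_i^{3/4}}.$$
By [Z, Lemma 4.4], the series converges absolutely, and the terms with $\max n_i>y$ contribute $O(y^{-1/2+\varepsilon})$. The constants in (1.3) are
$$C_k=\frac{\kappa^k(2\pi)^{-k(l-1/4)}\,\mathfrak M_k}{1+k(l-1/4)}\quad\text{for }R,\qquad C_k=\frac{(-\pi)^{-k}\,\mathfrak M_k}{1+k/4}\quad\text{for }R_\circ.$$

Let $T=X^2$. By a change of variable and dyadic summation, it suffices to show that the mean of $E^k$ over $[X,2X]$, weighted by any fixed power of $t$, is $\mathfrak M_k+O(T^{-\delta_k+\varepsilon})$.

**Removing the high frequencies.** Let $y$ be a power of $4$, with $y\asymp T^{1/7}$ if $k=5$ and $y\asymp T^{1/31}$ if $6\le k\le10$. Put $f_1=E_{\le\sqrt y}$ and $f_2=E-f_1$.

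Robert and Sargos [RS, Theorem 2] show that $O(N^{2+\varepsilon}+\delta N^{4+\varepsilon})$ quadruples $n_i\asymp N$ satisfy
$$|\sqrt{n_1}+\sqrt{n_2}-\sqrt{n_3}-\sqrt{n_4}|\le\delta\sqrt N.$$
Hence $\|E_H\|_4^4\lesssim H^{-2}+H/X$. With Lemma 4 and (6.5), this gives
$$\|f_2\|_4\lesssim y^{-1/4},\qquad\|f_1\|_A+\|f_2\|_A\lesssim1.$$

We have $E^k-f_1^k-kf_1^{k-1}f_2\ll(|f_1|+|f_2|)^{k-2}f_2^2$. Let $p=2A/(A-k+2)$. By Hölder's inequality and interpolation, the mean of this error is
$$\lesssim\|f_2\|_p^2\lesssim y^{-\min(1/2,\ (A-k)/(A-4))}.\tag{7.1}$$

In $f_1^k+kf_1^{k-1}f_2$, expand $f_2$ by Lemma 4 with $H\asymp X^{2/3}$. This costs $O(T^{-1/12+\varepsilon})$. We obtain a sum of exponentials $e(t\alpha)$ with $\alpha=\sum\pm\sqrt{n_i}$, in which all but at most one of the $n_i$ are at most $4y$.

The terms with $\alpha=0$ give $\mathfrak M_k+O(y^{-1/2+\varepsilon})$. Every other term has mean
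$$\lesssim(n_1\cdots n_k)^{-3/4}\min\big(1,(X|\alpha|)^{-1}\big).$$
The terms with $|\alpha|\ge1$ contribute $\lesssim y^{k/4}/X$, which is acceptable. Here we use that $|\alpha|\gg\sqrt{n_i}$ if $n_i$ exceeds a large multiple of $y$.

**Near relations.** It remains to treat $0<|\alpha|<1$. Collecting terms with the same squarefree part gives a unique expression
$$\alpha=\pm\sqrt{\nu_1}\pm\dots\pm\sqrt{\nu_m},\qquad2\le m\le k,\quad y\gg\nu_1>\dots>\nu_m,$$
in which the $\nu_i$ have distinct squarefree parts.

The sum of $(n_1\cdots n_k)^{-3/4}$ over the tuples giving this $\alpha$ is $O((\nu_1\cdots\nu_m)^{-3/4})$. Indeed, a group with squarefree part $d$ and sum $b\sqrt d\ne0$ has total weight $O(d^{-3/4}|b|^{-3/2})$. A group with sum $0$ has at least two members, so its total weight is $\ll\sum_dd^{-3/2}\ll1$.

Restrict to dyadic ranges $\nu_i\asymp N_i$, and put $N=N_1$. Since $|\alpha|<1$, we have $N_2\asymp N$.

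Put $w_s=2^{s-1}-1$. A nonzero signed sum of at most $s$ square roots of integers $O(N)$ has modulus $\gg N^{-w_s/2}$. This holds because its square is an algebraic integer with at most $2^{s-1}$ conjugates, each $O(N)$.

Let $2\le j\le k/2$, and suppose $N^{w_{2j}}\ll T$. Fix the signs and the $\nu_i$ with $i>j$. The resulting values of $\alpha$ are $\gg N^{-w_{2j}/2}\gg1/X$ apart, and have modulus $\gg N^{-w_k/2}$. So, summing over these values,
$$\sum_\alpha\min\big(1,(X|\alpha|)^{-1}\big)\lesssim\min\big(1,(N^{w_k}/T)^{1/2}\big).$$
Moreover,
$$\prod_{i\le\min(j,m)}N_i^{-3/4}\prod_{j<i\le m}N_i^{1/4}\ll N^{-c_j},\qquad c_j=\min\big(\tfrac32,\ j-\tfrac k4\big).$$
The dyadic range therefore contributes
$$\lesssim N^{-c_j}\min\big(1,(N^{w_k}/T)^{1/2}\big)\ll\min\big(N^{-c_j},\ T^{-c_j/w_k}\big).$$

We choose $j$ as follows, and record the power of $T$ saved.

- For $k=5$, take $j=2$. The saving is $1/20$.
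- For $k=6,7,8$, take $j=3$. The savings are $3/62$, $5/252$ and $1/127$.
- For $k=9,10$ and $N\le T^{1/127}$, take $j=4$. The savings are $1/170$ and $3/1022$.
- For $k=9,10$ and $N>T^{1/127}$, take $j=3$. The savings are $3/508$ and $1/254$.

For $A=136/13$, the savings in (7.1) for $k=5,\dots,10$ are
$$\tfrac1{14},\quad\tfrac1{62},\quad\tfrac1{62},\quad\tfrac8{651},\quad\tfrac{19}{2604},\quad\tfrac1{434}.$$
For $A=196/19$, the last three become $\frac{11}{930}$, $\frac5{744}$ and $\frac1{620}$. Taking the least saving for each $k$ gives the stated values of $\delta_k$. This completes the proof of the theorem. ∎
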